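\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,a4wide}

\newcommand{\R}{\mathbb{R}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\Teich}{\mathcal{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\Sp}{\mathrm{Sp}}

\newtheorem{theo}{Theorem}
\newtheorem{coro}[theo]{Corollary}
\renewcommand{\thetheo}{\Alph{theo}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}

\title{Interpolating surface group actions by Fuchsian representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider an action of a closed surface group on a strongly hyperbolic space, such as a $\CAT(-1)$ space, and a metric satisfying the reverse Ptolemy inequality, such as a metric of curvature at least $-1$ on the surface. We prove that if the first is shorter than the second on simple curves, then a Fuchsian representation lies between them on all curves. This extends the domination theorems of Deroin--Tholozan and Martin-Baillon beyond $\CAT(-1)$ targets, and gives the exact Thurston distance from any hyperbolic structure to the dominating ones. We also prove that every action on a $\delta$-hyperbolic space is dominated by $K\delta$ times a Fuchsian length spectrum, with $K$ a universal constant, and that every maximal representation into $\Sp(2n,\R)$ dominates a Fuchsian one.
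\end{abstract}

\maketitle

\section*{Introduction}

Let $S$ be a closed connected oriented surface of genus at least $2$, with fundamental group $\Gamma$. We regard the points of its Teichm\"uller space $\Teich$ as Fuchsian representations. An isometric action $\rho$ of $\Gamma$ on a metric space $X$ has a \emph{length spectrum}
\[L_\rho(\gamma)=\lim_{n\to\infty}\tfrac1n\, d_X(o,\rho(\gamma)^no),\]
and a left-invariant pseudo-metric $E$ on $\Gamma$ has a length spectrum $L_E$ defined in the same way. A Fuchsian representation $j$ \emph{dominates} $\rho$ if $L_\rho\le L_j$. It does so \emph{strictly} if $L_\rho\le\kappa L_j$ for some $\kappa<1$. When $X$ is a complete $\CAT(-1)$ space, strict domination is equivalent to the existence of an equivariant contraction $\H^2\to X$ (Proposition \ref{p:contraction}).

Deroin and Tholozan \cite{DT} proved that a dominating $j$ exists when $X$ is a Hadamard manifold of curvature at most $-1$, and that the domination can be made strict unless $\rho$ is Fuchsian on an invariant plane. For $X=\H^2$ this is also due to Gu\'eritaud, Kassel and Wolff \cite{GKW}. After work of Daskalopoulos, Mese, Sanders and Vdovina \cite{DMSV}, Martin-Baillon \cite{MB} extended the theorem to all complete $\CAT(-1)$ spaces. For Riemannian targets, Tholozan \cite{Tho1} showed that the strictly dominating representations form a cell.

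We address two questions left open by these results. How short can the dominating representation be chosen? And how much of the curvature assumption is needed? The answers involve an inequality between four points. Write $d_{ik}$ for the distance between $x_i$ and $x_k$. The space $X$ is \emph{strongly hyperbolic} \cite{NS} if
\begin{equation}\label{eq:ptolemy}
e^{(d_{13}+d_{24})/2}\le e^{(d_{12}+d_{34})/2}+e^{(d_{14}+d_{23})/2}
\end{equation}
for all $x_1,\dots,x_4\in X$. It need not be geodesic, proper or complete. Every $\CAT(-1)$ space is strongly hyperbolic \cite[Theorem 5.1]{NS}. After rescaling, so are Green metrics on hyperbolic groups \cite{NS}, and a dense family of geodesic currents on $S$ whose dual metrics are not $\CAT(0)$ \cite{JM}. We pair \eqref{eq:ptolemy} with the opposite inequality, imposed at infinity.

\begin{defi}
A left-invariant pseudo-metric $E$ on $\Gamma$ is \emph{geometric} if it is quasi-isometric to a word metric and $E(x,y)+E(y,z)-E(x,z)$ is uniformly bounded when $y$ lies on a word geodesic from $x$ to $z$. It is \emph{reverse Ptolemaic} if, in addition,
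\begin{equation}\label{eq:reverse}
\limsup\Big(e^{(E_{12}+E_{34}-E_{13}-E_{24})/2}+e^{(E_{14}+E_{23}-E_{13}-E_{24})/2}\Big)\le1
\end{equation}
whenever $x_1,\dots,x_4\in\Gamma$ tend to four distinct, cyclically ordered points of $\partial\Gamma$.
\end{defi}

Riemannian metrics of curvature at least $-1$ on $S$ give examples (Lemma \ref{l:toponogov}), and so do maximal representations (Section \ref{s:higher}). Our main result is the following.

\begin{theo}\label{t:main}
Let $\rho$ be an isometric action of $\Gamma$ on a strongly hyperbolic space, and let $E$ be a reverse Ptolemaic metric. Assume that $L_\rho(\gamma)\le L_E(\gamma)$ for every simple closed curve $\gamma$. Then there is a Fuchsian representation $j$ such that
\[L_\rho\le L_j\le L_E\quad\text{on all of }\Gamma.\]
Moreover, any Fuchsian $j$ with $L_\rho\le L_j$ and $L_\rho\ne L_j$ is a limit of Fuchsian representations that strictly dominate $\rho$. Likewise, any Fuchsian $j$ with $L_j\le L_E$ and $L_j\neq L_E$ is a limit of Fuchsian representations strictly dominated by $E$.
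\end{theo}

For two conformal metrics on $S$, one of curvature at most $-1$ and one of curvature at least $-1$, the Ahlfors--Schwarz--Pick lemma places a hyperbolic metric between them. Theorem \ref{t:main} gives such an interpolation when there is no conformal structure in common.

\subsection{Optimal domination}
Thurston's asymmetric distance from $j_0$ to $j$ is $\log\sup_\gamma L_j(\gamma)/L_{j_0}(\gamma)$. It is nonnegative, and it is the logarithm of the best Lipschitz constant between the two marked surfaces \cite{Thu}. For $C\geq1$, a hyperbolic metric with distances multiplied by $C$ is reverse Ptolemaic. Theorem \ref{t:main} thus has the following consequence.

\begin{coro}\label{c:optimal}
Let $\rho$ be an action of $\Gamma$ on a strongly hyperbolic space and let $j_0$ be any Fuchsian representation. Set
\[C=\max\Big(1,\ \sup_{\gamma\text{ simple}}L_\rho(\gamma)/L_{j_0}(\gamma)\Big).\]
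Then some Fuchsian $j$ satisfies $L_\rho\le L_j\le CL_{j_0}$. Hence the Thurston distance from $j_0$ to the set of representations dominating $\rho$ is exactly $\log C$. Unless $L_\rho=L_j$, an arbitrarily small deformation of $j$ dominates $\rho$ strictly.
\end{coro}

For complete $\CAT(-1)$ targets, the exceptional case is the one in which $\rho$ is Fuchsian on an invariant plane \cite{MB}. In all other cases, for each $\varepsilon>0$ we obtain equivariant maps $\H^2_{j_0}\to\H^2_j\to X$, where the first is $(C+\varepsilon)$-Lipschitz and the second is a contraction. To our knowledge, this control on $j$ is new even for $X=\H^2$.

\subsection{Gromov hyperbolic targets and the Bers constant}
A metric space is \emph{$\delta$-hyperbolic} if
\begin{equation}\label{eq:delta}
d_{13}+d_{24}\le\max(d_{12}+d_{34},\,d_{14}+d_{23})+2\delta
\end{equation}
for any four points. Strongly hyperbolic spaces are $(\log2)$-hyperbolic. Up to a multiplicative constant, \eqref{eq:delta} is all that domination requires.

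\begin{theo}\label{t:gromov}
There is a constant $K$, independent of the genus of $S$, with the following property. For every $\delta>0$ and every isometric action $\rho$ of $\Gamma$ on a $\delta$-hyperbolic metric space, some Fuchsian representation $j$ satisfies $L_\rho\le K\delta\,L_j$.
\end{theo}

The action is arbitrary: it need not be faithful, discrete or non-elementary. Rescaling $\H^2$ shows that the linear dependence on $\delta$ is optimal. As in \cite{DT}, it follows that $S$ has a pants decomposition whose curves have $\rho$-length at most $K\delta$ times the Bers constant. Curve graphs are uniformly hyperbolic \cite{HPW}, so a single constant also works for all homomorphisms from surface groups to mapping class groups, acting on curve graphs.

\subsection{Maximal representations}
For $\sigma:\Gamma\to\Sp(2n,\R)$, let $L_\sigma(\gamma)$ be $2/n$ times the logarithm of the spectral radius of $\Lambda^n\sigma(\gamma)$. For the diagonal embedding of a Fuchsian representation, this is the hyperbolic length.

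\begin{coro}\label{c:maximal}
If $\sigma:\Gamma\to\Sp(2n,\R)$ is maximal, there is a Fuchsian $j$ such that either $L_j=L_\sigma$, or $L_j\le\kappa L_\sigma$ for some $\kappa<1$.
\end{coro}

In rank $2$ this is a theorem of Collier, Tholozan and Toulisse \cite{CTT}, reproved with pleated surfaces by Mazzoli and Viaggi \cite{MV}. Comparisons of Hitchin representations with Fuchsian ones, with each other and with their complex deformations appear in \cite{Tho2,Gup,BG}.

\subsection{Strategy of the proof}
We minimize over $\Teich$ the larger of the two numbers $\sup L_\rho/L_j$ and $\sup L_j/L_E$. If the minimum exceeds $1$, inequalities \eqref{eq:ptolemy} and \eqref{eq:reverse} force the extremal geodesic currents of both ratios to be measured laminations. At a minimum, two such laminations have the same length differential. They are therefore equal, and this contradicts the assumption on simple curves. For Theorem \ref{t:gromov}, extremal currents may have self-intersections, but only at small angles. We show that such a current cannot be critical.

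That extremal stretching occurs along a lamination was discovered by Thurston \cite{Thu}, and extended in \cite{GK} and \cite{MV}. Those papers obtain the reduction to simple curves in their settings. Our substitute for optimal Lipschitz maps is a variant of Ma\~n\'e's potential from ergodic optimization; see \cite{DK} for that viewpoint on stretch maps. The potentials of Subsection \ref{ss:potential} are the support functions of flat Lorentzian geometry \cite{Mess,BS}.

Section \ref{s:prelim} collects preliminary material. Theorem \ref{t:main} is proved in Section \ref{s:proof}, Theorem \ref{t:gromov} in Section \ref{s:gromov}, and Corollary \ref{c:maximal} in Section \ref{s:higher}.

\section{Length spectra and invariant measures}\label{s:prelim}

\subsection{From lengths to distances}
Fix a finite symmetric generating set of $\Gamma$. By the Morse lemma, the orbit metric of any Riemannian metric on $S$ is geometric. For the same reason, a geometric metric is additive up to a bounded error along the geodesics of any hyperbolic structure.

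Let $(x|y)_o$ denote the Gromov product in a $\delta$-hyperbolic space $X$. Suppose that $(x_{i-1}|x_{i+1})_{x_i}\le B$ and $d_X(x_i,x_{i+1})>2B+2\delta$ for all $i$. An induction gives $(x_0|x_{i+1})_{x_i}\le B+\delta$, hence the classical estimate
\begin{equation}\label{eq:chain}
d_X(x_0,x_N)\ge\sum_{i<N}\big(d_X(x_i,x_{i+1})-2B-2\delta\big).
\end{equation}
Applied to an orbit, with $\rho$ omitted from the notation, it yields
\begin{equation}\label{eq:stable}
L_\rho(\gamma)\ge d_X(o,\gamma o)-2(\gamma o|\gamma^{-1}o)_o-2\delta.
\end{equation}

The next lemma is well known for non-elementary actions. We need it in general.

\begin{lem}\label{l:additive}
Let $\rho$ be an action on a $\delta$-hyperbolic space $X$, and let $E$ be a geometric metric with $L_\rho\le L_E$. Let $X_R$ be the set of points moved at most $R$ by each generator. There is a constant $B=B(R)$ such that $d_X(o,\gamma o)\le E(1,\gamma)+B$ for all $o\in X_R$ and $\gamma\in\Gamma$.
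\end{lem}

\begin{proof}
Rescaling $d_X$ and $E$ together, assume $\delta\le\log2$. Call a sequence $(z_k)$ in $X$ \emph{almost fixed} if $(z_k|\gamma z_k)_o\to\infty$ for every $\gamma\in\Gamma$. This does not depend on $o$.

Suppose first that there is no such sequence. Then $X_R$ is bounded, so it suffices to treat a single point $o$. Assume that $d_X(o,\gamma_ko)-E(1,\gamma_k)\to\infty$. For fixed $\gamma$ we have $L_\rho(\gamma\gamma_k)\le E(1,\gamma_k)+E(1,\gamma)$. So \eqref{eq:stable}, applied to $\gamma\gamma_k$, gives $(\gamma\gamma_ko|\gamma_k^{-1}o)_o\to\infty$. This holds in particular for $\gamma=1$. By hyperbolicity $(\gamma_ko)$ is almost fixed, a contradiction.

Now let $(z_k)$ be almost fixed, let $o\in X_R$, and put $D(x,y)=d_X(xo,yo)$. After extraction, $b(x)=\lim\big(d_X(o,z_k)-d_X(xo,z_k)\big)$ exists for every $x\in\Gamma$. Inequality \eqref{eq:delta} for the points $xo,xyo,z_k,xz_k$ gives $|b(xy)-b(x)-b(y)|\le2\delta$. Since $|b(x)|\le D(1,x)$, we get $|b|\le L_\rho+2\delta$, and so
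\[|b(x)-b(y)|\le E(x,y)+4\delta.\]
Set $q(x,y)=\exp\frac12\big(D(x,y)+b(x)+b(y)\big)$. Inequality \eqref{eq:delta}, with $z_k$ as fourth point, gives $q(x,z)\le2\max(q(x,y),q(y,z))$. By Frink's lemma \cite{Fri}, this implies $q(x_0,x_N)\le4\sum q(x_i,x_{i+1})$ for every chain.

Take a word geodesic $1=x_0,\dots,x_N=\gamma$, and put $t_i=E(1,x_i)$ and $\tau=\frac12(b(\gamma)+t_N)$. Then $q(x_i,x_{i+1})\le e^{R+b(x_i)}$ and
\[b(x_i)\le\min\big(t_i,\ b(\gamma)+t_N-t_i\big)+O(1)=\tau-|t_i-\tau|+O(1).\]
Since $E$ is geometric, each unit interval contains boundedly many $t_i$. Summing a geometric series gives $q(1,\gamma)\le e^{\tau+R+O(1)}$. This means $D(1,\gamma)\le E(1,\gamma)+2R+O(1)$, with a constant independent of $o$.
\end{proof}

\subsection{First variation of length}
Fix $j\in\Teich$ and let $g$ be its hyperbolic metric. By a \emph{measure} we mean a finite positive Borel measure $m$ on $T^1S$, invariant under the geodesic flow and under $v\mapsto-v$. Its lift to $T^1\H^2$ is $\mu\otimes dt$, where $\mu$ is a Radon measure on the space of oriented geodesics. Expressions such as ``almost every geodesic'' refer to $\mu$. Two geodesics \emph{cross} if they meet transversally. We call $m$ a \emph{lamination} if no two geodesics in the support of $\mu$ cross; the zero measure is allowed. We write $m_\gamma$ for the probability measure carried by the closed geodesic $\gamma$.

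Let $\cQ$ be the space of trace-free, divergence-free symmetric $2$-tensors on $S$, that is, of real parts of holomorphic quadratic differentials. It is identified with $T_j\Teich$, and each $h\in\cQ$ is the derivative at $t=0$ of a smooth path $g_t$ of hyperbolic metrics \cite{Tro}. Let $j_t$ be the holonomy of $g_t$. Define $I(m)\in\cQ^*$ by
\[I(m)(h)=\frac12\int h(v,v)\,dm(v).\]

\begin{lem}\label{l:variation}
We have $L_{j_t}(\gamma)/L_j(\gamma)=1+t\,I(m_\gamma)(h)+o(t)$, uniformly in $\gamma\ne1$.
\end{lem}

\begin{proof}
For the upper bound, measure the $g$-geodesic with $g_t$. For the lower bound, note that the $g_t$-geodesic has geodesic curvature $O(t)$ for $g$. Its lift is therefore uniformly $C^1$-close to the axis of $\gamma$, and the average of $\frac12h(v,v)$ along it is $I(m_\gamma)(h)+o(1)$. Its $g$-length is at least $L_j(\gamma)$, and the estimate follows.
\end{proof}

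\subsection{The potential of a measure}\label{ss:potential}
A measure $m$ defines a distributional symmetric tensor $T_m$ on $S$ by $\langle T_m,h\rangle=\int h(v,v)\,dm$. Its trace is the projection of $m$ to $S$. Consider the operator
\[\cA w=(\Delta w-w)\,g-\nabla^2w.\]
The trace of $\cA w$ is $\Delta w-2w$. Its divergence vanishes, because the curvature is $-1$. On $\H^2\subset\R^{2,1}$, the equation $\cA w=0$ forces $w$ to be smooth with $\nabla^2w=wg$. So the kernel of $\cA$ consists of the \emph{linear} functions, the restrictions of linear forms. They satisfy $w''=w$ along geodesics.

Represent an oriented geodesic by its unit normal $n\in\R^{2,1}$, fix $p_0\in\H^2$, and set
\[w_m(p)=\frac12\int\Big(|\langle n,p\rangle|-\operatorname{sgn}\langle n,p_0\rangle\,\langle n,p\rangle\Big)\,d\mu(n).\]
Only the geodesics meeting $[p_0,p]$ contribute, so $w_m$ is finite and continuous. The tensor $\cA(\frac12|\langle n,\cdot\rangle|)$ is $v\otimes v$ times arclength on the geodesic $n^\perp$, where $v$ is its unit tangent. Hence $\cA w_m$ is the lift of $T_m$. Along any geodesic we have, in the sense of distributions,
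\begin{equation}\label{eq:convex}
w_m''\ge w_m,\quad\text{with equality on open segments crossed by almost no geodesic.}
\end{equation}
Indeed, this holds for each function $|\langle n,\cdot\rangle|$. The construction and \eqref{eq:convex} apply to any Radon measure $\mu$ on geodesics, invariant or not.

\begin{lem}\label{l:potential}
If $I(m_1)=I(m_2)$, there is a continuous $\Gamma$-invariant function $w$ on $\H^2$ that differs from $w_{m_1}-w_{m_2}$ by a linear function.
\end{lem}

\begin{proof}
Let $T=T_{m_1}-T_{m_2}$. It is divergence-free, since locally it lies in the image of $\cA$. Solve $(\Delta-2)w=\operatorname{tr}T$ in distributions on $S$. Then $h=T-\cA w$ is trace-free and divergence-free, so $h\in\cQ$ by Weyl's lemma. We have $\langle T,h\rangle=0$ by assumption, and $\langle\cA w,h\rangle=0$ by integration by parts. Thus $h=0$, and the lift of $w$ differs from $w_{m_1}-w_{m_2}$ by an element of $\ker\cA$.
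\end{proof}

Part (a) below is a theorem of Kerckhoff and Thurston \cite{Ker,Thu}.

\begin{prop}\label{p:critical}
\textup{(a)} Two laminations with $I(m_1)=I(m_2)$ are equal.

\textup{(b)} Let $m\ne0$ and $I(m)=0$. Then there is a positive function $f$ on $S$ such that $\cA f=-T_m$ and $\log f$ is $1$-Lipschitz. Moreover, every geodesic is crossed by a set of geodesics of positive measure.
\end{prop}

\begin{proof}
(a) Let $w$ be as in Lemma \ref{l:potential}, and suppose that it has a negative minimum at $p$. Some open segment through $p$ is crossed by no leaf of $m_1$: take a piece of a leaf, or a segment missing all leaves. Along it, $w''\le w<0$ near $p$ by \eqref{eq:convex}, which is impossible at a minimum. So $w\ge0$, and $w\le0$ by symmetry. Therefore $T_{m_1}=T_{m_2}$. For a lamination, the density of $T_m$ with respect to its trace is $v\otimes v$, with $v$ tangent to the leaves. So $T_m$ determines $m$.

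(b) Apply Lemma \ref{l:potential} to $m$ and $0$, and put $f=-w$. Then $f''\le f$ along geodesics, which excludes a negative minimum. So $f\ge0$. On a segment $[0,T]$, the maximum principle gives $f(t)\ge f(0)\sinh(T-t)/\sinh T$. Letting $T\to\infty$, we get $f(t)\ge e^{-t}f(0)$. Since $f\not\equiv0$, it is positive and $\log f$ is $1$-Lipschitz. Along a geodesic crossed by almost no geodesic, $f$ would be a bounded positive solution of $f''=f$, and there is none.
\end{proof}

\section{Proof of Theorem \ref{t:main}}\label{s:proof}

\subsection{Tight geodesics}
Fix $j$. We identify $\Gamma$ with the orbit of $p_0$ in $\H^2$, and write $d$ for the hyperbolic distance. In this subsection $u=D_1-D_2$, where $D_1$ is a left-invariant pseudo-metric on $\Gamma$ and $D_2$ is a geometric metric. We assume that \emph{$u$ is bounded above}.

For distinct $\xi,\eta\in\partial\H^2$, let
\[U(\xi,\eta)=\limsup_{x\to\xi,\ y\to\eta}u(x,y)\in[-\infty,\infty),\qquad\beta(\xi)=\sup_{\eta\ne\xi}U(\xi,\eta).\]
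The function $U$ is symmetric, $\Gamma$-invariant and upper semicontinuous. We call the geodesic $(\xi,\eta)$ \emph{tight} if $U(\xi,\eta)=\beta(\xi)=\beta(\eta)>-\infty$.

Choose an equivariant continuous partition of unity $(\chi_x)_{x\in\Gamma}$ on $\H^2$ with compact supports, and put $\bar u(p,q)=\sum\chi_x(p)\chi_y(q)u(x,y)$. This continuous invariant function is within bounded distance of $u(x,y)$ when $x,y$ are within bounded distance of $p,q$. Since $D_2$ is geometric, there is $B\geq0$ such that $\bar u\le B$ and
\begin{equation}\label{eq:subadd}
\bar u(p,r)\le\bar u(p,q)+\bar u(q,r)+B\qquad\text{for }q\in[p,r].
\end{equation}
Let $v_t$ be the position at time $t$ of the geodesic directed by a lift of $v\in T^1S$. For a probability measure $m$, the function $a_m(T)=B+\int\bar u(v_0,v_T)\,dm$ is subadditive. Hence
\[s(m)=\lim_{T\to\infty}a_m(T)/T=\inf_{T>0}a_m(T)/T\]
is a nonpositive, affine, upper semicontinuous function of $m$. On closed geodesics,
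\[s(m_\gamma)=\big(L_{D_1}(\gamma)-L_{D_2}(\gamma)\big)/L_j(\gamma).\]
The set $\cM(u)=\{m: s(m)=0\}$ is therefore compact and convex. It contains every limit of measures $m_{\gamma_k}$ with $s(m_{\gamma_k})\to0$.

\begin{lem}\label{l:tight}
\textup{(a)} If $U(\xi,\eta)>-\infty$, then $\bar u$ is bounded on pairs of points of $(\xi,\eta)$.

\textup{(b)} If $m\in\cM(u)$, almost every geodesic is tight.
\end{lem}

\begin{proof}
(a) Take $x_k\to\xi$ and $y_k\to\eta$ with $\bar u(x_k,y_k)\geq-A$. Any two points $p,q$ of the geodesic are limits of points $p_k,q_k\in[x_k,y_k]$. By \eqref{eq:subadd}, $\bar u(p_k,q_k)\ge-A-4B$.

(b) We have $\int\bar u(v_{-T},v_T)\,dm\ge-B$ for all $T$. As $\bar u$ is bounded above, Fatou's lemma gives $\limsup_T\bar u(v_{-T},v_T)>-\infty$ almost everywhere. So $U>-\infty$ almost everywhere.

Almost every $v$ is also recurrent in both directions. Let $(\xi,\eta)$ be the geodesic of such a vector, and let $\zeta\ne\eta$. The geodesic $(\zeta,\eta)$ is asymptotic to $(\xi,\eta)$. By recurrence, some $\Gamma$-translates of it converge to $(\xi,\eta)$. Invariance and semicontinuity give $U(\zeta,\eta)\le U(\xi,\eta)$. Hence $\beta(\eta)=U(\xi,\eta)$, and the same holds at $\xi$.
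\end{proof}

We now bring in the Ptolemy inequalities. Let $\xi_1,\dots,\xi_4$ be cyclically ordered, and let $\varphi$ be one of the angles at which $(\xi_1,\xi_3)$ and $(\xi_2,\xi_4)$ cross. As $x_i\to\xi_i$,
\begin{equation}\label{eq:PQ}
e^{(d_{12}+d_{34}-d_{13}-d_{24})/2}\to P,\qquad e^{(d_{14}+d_{23}-d_{13}-d_{24})/2}\to Q,
\end{equation}
where $\{P,Q\}=\{\sin^2\frac\varphi2,\cos^2\frac\varphi2\}$. In particular $P+Q=1$. Write $D(x,y)=d_X(xo,yo)$ for an orbit pseudo-metric of $\rho$.

\begin{lem}\label{l:crossing}
Let $c>0$, and suppose that $(\xi_1,\xi_3)$ and $(\xi_2,\xi_4)$ are tight for $u$.
\begin{enumerate}
\item[(a)] Let $u=D-cd$ with $X$ strongly hyperbolic, or $u=d/c-E$ with $E$ reverse Ptolemaic. Then $c\le1$. If $c=1$, the four sides $(\xi_i,\xi_{i+1})$ are tight.
\item[(b)] Let $u=D-cd$ with $X$ $\delta$-hyperbolic. Then $e^{\delta}\max(P,Q)^c\ge1$.
\end{enumerate}
\end{lem}

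\begin{proof}
Write $U_{ik}=U(\xi_i,\xi_k)$, and put $a=U_{13}$, $b=U_{24}$. Each side shares an endpoint with each diagonal, so
\begin{equation}\label{eq:sides}
U_{12},\,U_{23},\,U_{34},\,U_{14}\le\min(a,b).
\end{equation}
Choose $x_i\to\xi_i$ with $u(x_1,x_3)\to a$ and $u(x_2,x_4)\to b$.

If $u=D-cd$, inequalities \eqref{eq:ptolemy} and \eqref{eq:PQ} give
\[1\le P^c\,e^{(U_{12}+U_{34}-a-b)/2}+Q^c\,e^{(U_{14}+U_{23}-a-b)/2}.\]
If $u=d/c-E$, inequalities \eqref{eq:reverse} and \eqref{eq:PQ} give
\[1\ge P^{1/c}\,e^{(a+b-U_{12}-U_{34})/2}+Q^{1/c}\,e^{(a+b-U_{14}-U_{23})/2}.\]
By \eqref{eq:sides} we obtain $P^c+Q^c\ge1$ in the first case and $P^{1/c}+Q^{1/c}\le1$ in the second. Either way $c\le1$. If $c=1$, all the exponents must vanish. Then $a=b$ and $U=a$ on each side, so the sides are tight.

For (b), use \eqref{eq:delta} in place of \eqref{eq:ptolemy}. The sum in the first inequality is replaced by $e^\delta$ times its larger term.
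\end{proof}

\begin{lem}\label{l:rigid}
Let $u$ be as in Lemma \ref{l:crossing}(a), with $c=1$. If $I(m)=0$ for some $m\in\cM(u)$, then $L_{D_1}=L_{D_2}$.
\end{lem}

\begin{proof}
By Proposition \ref{p:critical}(b) and Lemma \ref{l:tight}, every geodesic is crossed by a tight one. By Zorn's lemma, choose a maximal set $Z\subset\partial\H^2$, with at least two points, any two points of which span a tight geodesic.

Suppose that $Z$ is not dense. Let $J$ be a component of the complement of its closure. The geodesic joining the ends of $J$ is crossed by a tight geodesic $(\zeta,\zeta')$ with $\zeta\in J$. There are points of $Z$ strictly on both sides of $(\zeta,\zeta')$. Given $z\in Z\setminus\{\zeta'\}$, pick $z'\in Z$ on the other side. Then $(z,z')$ is tight and crosses $(\zeta,\zeta')$, so $(z,\zeta)$ is tight by Lemma \ref{l:crossing}. Thus $\zeta$ can be added to $Z$, a contradiction.

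So $Z$ is dense. The function $\beta$ is constant on $Z$, say equal to $a$, and $U=a$ on pairs of points of $Z$. By semicontinuity $U\ge a$ everywhere. Lemma \ref{l:tight}(a), applied to the axis of $\gamma$, shows that $u(1,\gamma^n)$ is bounded for every $\gamma$.
\end{proof}

\subsection{The two best constants}
For an action $\rho$ on a Gromov hyperbolic space and a geometric metric $E$, set
\[C_-(j)=\sup_{\gamma\ne1}\frac{L_\rho(\gamma)}{L_j(\gamma)},\qquad C_+(j)=\sup_{\gamma\ne1}\frac{L_j(\gamma)}{L_E(\gamma)}.\]
Both are finite. They are continuous, since nearby hyperbolic metrics are bi-Lipschitz with constant close to $1$. The function $C_+$ is proper, since the lengths of a filling system of curves are bounded on its sublevel sets.

When $C_-(j)>0$, put $u_-=D-C_-(j)\,d$. Put also $u_+=d/C_+(j)-E$. Both are bounded above by Lemma \ref{l:additive}, applied to the actions $\rho$ and $j$ respectively. The sets $\cM_\pm=\cM(u_\pm)$ are nonempty, by the definition of $C_\pm$.

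\begin{lem}\label{l:danskin}
For every $h\in\cQ$,
\[\limsup_{t\downarrow0}\frac1t\log\frac{C_\pm(j_t)}{C_\pm(j)}\le\max_{m\in\cM_\pm}\ \pm I(m)(h).\]
\end{lem}

\begin{proof}
Let $t_k\downarrow0$ realize the upper limit for $C_-$. Choose $\gamma_k$ with $L_\rho(\gamma_k)/L_{j_{t_k}}(\gamma_k)\ge(1-t_k^2)\,C_-(j_{t_k})$. Then $L_\rho(\gamma_k)/L_j(\gamma_k)\to C_-(j)$, so after extraction $m_{\gamma_k}\to m\in\cM_-$. By Lemma \ref{l:variation},
\[(1-t_k^2)\frac{C_-(j_{t_k})}{C_-(j)}\le\frac{L_j(\gamma_k)}{L_{j_{t_k}}(\gamma_k)}=1-t_kI(m)(h)+o(t_k).\]
The proof for $C_+$ is the same, with the ratio $L_{j_{t_k}}/L_j$.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}
The function $\max(C_-,C_+)$ is continuous and proper. Let $c$ be its minimum, attained at $j$. We must show that $c\le1$, so assume $c>1$.

Call the sign $\pm$ \emph{active} if $C_\pm(j)=c$. Consider the convex hull in $\cQ^*$ of the sets $\pm I(\cM_\pm)$, for the active signs. It is compact. If it missed $0$, some $h\in\cQ$ would be negative on it, and by Lemma \ref{l:danskin} the function $\max(C_-,C_+)$ would decrease along $j_t$. Hence
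\[I(m_-)=I(m_+)\]
for two measures that are not both zero, where $m_\pm$ is a multiple of an element of $\cM_\pm$ if the sign is active, and is zero otherwise.

Tight geodesics are dense in the support of $m_\pm$, by Lemma \ref{l:tight}. No two of them cross, by Lemma \ref{l:crossing}. Crossing is an open condition, so $m_-$ and $m_+$ are laminations. By Proposition \ref{p:critical}(a), $m_-=m_+\ne0$. Both signs are therefore active, and some leaf is tight for both $u_-=D-cd$ and $u_+=d/c-E$.

It remains to pass to a simple closed curve. By Lemma \ref{l:tight}(a), there is $A$ such that $|\bar u_\pm|\le A$ on pairs of points of this leaf. By invariance and continuity, the same bound holds on each leaf of a minimal lamination contained in the closure of its projection. A minimal lamination is a Hausdorff limit of simple closed geodesics \cite[\S I.4.2]{CEG}. So for every $T$ there is a simple closed geodesic $\gamma$ such that $|\bar u_\pm(p,q)|\le A+1$ whenever $p,q$ lie on its axis and $d(p,q)\le2T$.

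Take points spaced $T$ apart on the axis, and let $x_i$ be nearest orbit points. With errors independent of $T$,
\begin{gather*}
D(x_i,x_{i+1})=cT+O(1),\qquad D(x_{i-1},x_{i+1})=2cT+O(1),\\
E(x_i,x_{i+1})=T/c+O(1).
\end{gather*}
For $T$ large, \eqref{eq:chain} for $D$ and the triangle inequality for $E$ give
\[L_\rho(\gamma)\ge\big(c-O(1/T)\big)L_j(\gamma)>\big(1/c+O(1/T)\big)L_j(\gamma)\ge L_E(\gamma).\]
This contradicts the hypothesis, and the first assertion follows.

Now let $j$ satisfy $L_\rho\le L_j$ and $L_\rho\ne L_j$. If $C_-(j)<1$, there is nothing to prove. If $C_-(j)=1$, Lemma \ref{l:rigid} shows that the compact convex set $I(\cM_-)$ misses $0$. Some $h$ is positive on it, and Lemma \ref{l:danskin} gives $C_-(j_t)<1$ for all small $t>0$. The same argument applies to $C_+$. \qed

\subsection{Curvature bounds and Lipschitz maps}
We now prove two statements used in the introduction.

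\begin{lem}\label{l:toponogov}
The orbit metric $E$ of a Riemannian metric of curvature at least $-1$ on $S$ is reverse Ptolemaic.
\end{lem}

\begin{proof}
Let $x_i\to\xi_i$ be as in \eqref{eq:reverse}. By the Morse lemma and planarity, minimizing segments $[x_1,x_3]$ and $[x_2,x_4]$ in the universal cover eventually meet, at a point that stays bounded. Let $r_i\to\infty$ be the distance from this point to $x_i$, and let $\varphi$ be the angle there between $x_1$ and $x_2$. Toponogov's theorem gives
\[\cosh E_{12}\le\cosh r_1\cosh r_2-\sinh r_1\sinh r_2\cos\varphi,\]
so $e^{E_{12}-r_1-r_2}\le\sin^2\frac\varphi2+o(1)$. The same bound holds for the pair $(3,4)$. It holds with $\cos^2\frac\varphi2$ for the pairs $(2,3)$ and $(1,4)$. Since $E_{13}+E_{24}=\sum r_i$, inequality \eqref{eq:reverse} follows.
\end{proof}

The following argument adapts ideas of Gu\'eritaud and Kassel \cite{GK}.

\begin{prop}\label{p:contraction}
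Let $X$ be a complete $\CAT(-1)$ space. If $L_\rho\le\kappa L_j$ with $0<\kappa<1$, there is a $(j,\rho)$-equivariant map $\H^2\to X$ with Lipschitz constant less than $1$.
\end{prop}

\begin{proof}
We use two facts. For $C\ge1$, a $C$-Lipschitz map from a subset of $\H^2$ to $X$ has a $C$-Lipschitz extension to $\H^2$ \cite[Theorem A]{LS}. The barycenter of probability measures on $X$ is $1$-Lipschitz for the $L^1$ Wasserstein distance \cite[Theorem 6.3]{Stu}.

Barycenters and a Lipschitz partition of unity give an equivariant $C_0$-Lipschitz map for some $C_0\ge1$. By Lemma \ref{l:additive}, there is $B$ such that \emph{every} equivariant $C_0$-Lipschitz map $F$ satisfies $d_X(F(p_0),F(q))\le\kappa\, d(p_0,q)+B$ for all $q$. Fix $r>\operatorname{diam}S$, then $r'>r$ such that $\kappa t+B\le t-r$ for $t\ge r'$. By residual finiteness, choose $\Gamma'\subset\Gamma$ of finite index $N$ such that the $\Gamma'$-translates of the ball $B(p_0,r'+1)$ are disjoint.

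Let $F$ be equivariant and $C$-Lipschitz, with $1\le C\le C_0$. The map equal to $F(p_0)$ on $B(p_0,r)$ and to $F$ outside $B(p_0,r')$ is $C$-Lipschitz. Extend it to $\H^2$, and repeat the modification $\Gamma'$-equivariantly. This gives a $\Gamma'$-equivariant $C$-Lipschitz map $F_1$. The barycenter of the $N$ maps $\rho(\gamma)\circ F_1\circ j(\gamma)^{-1}$, for $\gamma\in\Gamma/\Gamma'$, is $\Gamma$-equivariant. Near each point one of these maps is constant, so the barycenter is $C(1-1/N)$-Lipschitz. Since $N$ does not depend on $F$, finitely many such steps give a contraction.
\end{proof}

\section{Extension to Gromov hyperbolic spaces}\label{s:gromov}

Two new difficulties arise in Theorem \ref{t:gromov}. Tight geodesics may now cross at small angles, and $C_-$ need not attain its infimum. We handle the second by penalizing short curves, and the first by the lemma below. Put
\[W(j)=\max\big(1,\ \log(1/\operatorname{sys}j)\big),\]
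where $\operatorname{sys}j$ is the length of the shortest closed geodesic. Crossing angles are measured in $(0,\pi/2]$.

\begin{lem}\label{l:angle}
There is $\theta\in(0,1)$, independent of $S$ and $j$, with the following property. Let $m$ be a probability measure. Let $\nu$ be a measure of mass at most $\theta/(|\chi(S)|\,W(j))$, carried by closed geodesics of length at most $1$. If $I(m+\nu)=0$, then two geodesics in the support of $m$ cross at an angle at least $\theta$.
\end{lem}

\begin{proof}
Suppose not, and take a counterexample $(S_k,m_k,\nu_k)$ for each $\theta=1/k$. Let $f_k$ be the function given by Proposition \ref{p:critical}(b) for $m_k+\nu_k$. Taking traces,
\begin{equation}\label{eq:trace}
(2-\Delta)f_k\ \text{ is the projection of }m_k+\nu_k\text{ to }S_k.
\end{equation}
For a primitive closed geodesic of length $\ell\le1$, the \emph{collar} is its open $R$-neighborhood, where $\sinh R\,\sinh(\ell/2)=1/4$. Note that $e^R\le2/\ell$. By the collar lemma \cite[Chapter 4]{Bus}, the collars are disjoint embedded annuli, and there are at most $\frac32|\chi|$ of them. On their complement, the \emph{thick part}, the injectivity radius has a universal lower bound. The lifts of the collars to $\H^2$ are disjoint convex sets.

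\smallskip\noindent\emph{Step 1: normalization.}
Let $M_k$ be the maximum of $f_k$ on the thick part. In a collar, at distance $r$ from the core, we have $f_k\le M_ke^{R-r}$, and the circumference is $\ell\cosh r$. So the integral of $f_k$ over a collar is at most $4M_kR$, and $R\le2W$. By \eqref{eq:trace},
\[1\le2\int_{S_k}f_k=O\big(|\chi(S_k)|\,W\,M_k\big).\]
Divide $f_k$, $m_k$ and $\nu_k$ by $M_k$. Now $f_k$ has maximum $1$ on the thick part, $f_k\le2/\ell$ on a collar with core length $\ell$, and the mass of $\nu_k$ tends to $0$.

\smallskip\noindent\emph{Step 2: limits.}
Choose points $x_k\in S_k$, and identify the universal covers with $\H^2$ so that each $x_k$ lifts to a fixed point $x$. The functions $f_k/f_k(x_k)$ have $1$-Lipschitz logarithms, so they subconverge locally uniformly to a positive function $f$. By \eqref{eq:trace}, the lifts of $(m_k+\nu_k)/f_k(x_k)$ have locally bounded mass. They subconverge to $\mu\otimes dt$, where $\mu$ is a Radon measure on geodesics. The function $-f$ differs from the potential of $\mu$ by a linear function.

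Assume that the contribution of $\nu_k$ tends to $0$ on compact sets. The crossing angles of $m_k$ tend to $0$, so no two geodesics in the support of $\mu$ cross. By \eqref{eq:convex}, $f''=f$ along each of these geodesics. If $\mu=0$, then $f$ is linear. In both cases \emph{$f$ is unbounded}.

\smallskip\noindent\emph{Step 3: geodesics do not turn back in a collar.}
Suppose that a geodesic in the support of $m_k$ meets a lifted collar and stays at distance $r>0$ from its axis, so that $r<R$. The numbers $s_i=\sinh r\,\sinh(i\ell/2)$ satisfy $s_1<1/4$ and $s_{i+1}/s_i\le2\cosh\frac12<3$. Hence $s_i\in[\frac14,\frac34]$ for some $i$. Translate the geodesic by $i\ell$ along the axis. By the formula for Lambert quadrilaterals, the two geodesics cross, each making an angle $\arccos s_i$ with their axis of symmetry perpendicular to the core. Their crossing angle thus has a universal lower bound, which is impossible for large $k$. So, for large $k$, a geodesic of $m_k$ that meets a lifted collar meets its axis or is asymptotic to it.

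\smallskip\noindent\emph{Step 4: a collar carrying definite mass.}
Apply Step 2 with $x_k$ in the thick part and $f_k(x_k)=1$. The contribution of $\nu_k$ tends to $0$, because the injectivity radius at $x_k$ is bounded below. For large $k$, any compact connected set on which $f>1$ lies in a single lifted collar.

Suppose that $\mu=0$. Then $f$ is a positive linear function, so $\{f\le2\}$ is a ball or a horoball. Its complement contains a compact arc whose endpoints span a segment through $x$. By convexity $x$ lies in a lifted collar, which is false. So $\mu\ne0$.

Some geodesic in the support of $\mu$ therefore contains a ray on which $f>1$ and $f\to\infty$. Let $p$ be its origin. For large $k$, the point $p$ lies in a lifted collar, with core length $\ell_k$. This collar contains longer and longer initial segments of the ray. Since $f_k\le2/\ell_k$ there, $\ell_k\to0$.

Fix a ball $V$ around $p$, of radius at most $1/2$, so small that $f>1$ on its closure and that it embeds in every $S_k$. There is $a>0$ such that $m_k(T^1V)\ge2a$ for large $k$. By Step 3 and the symmetry $v\mapsto-v$, a subset of $T^1V$ of mass at least $a$ consists of vectors whose forward ray meets the axis or is asymptotic to it. Let such a vector be based at distance $r$ from the axis. At time $t$, the hyperbolic sine of its signed distance to the axis is
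\[\sinh r\cosh t-b\sinh t,\qquad\text{with }\sinh r\le b\le\cosh r.\]
At $t=r$ this lies in $[0,\frac12]$. So after flowing for a time equal to the distance from $p$ to the axis, all these vectors are within distance $1$ of the core. As $m_k$ is invariant, it gives mass at least $a$ to the $1$-neighborhood of the core.

Test \eqref{eq:trace} against a fixed cutoff function of the distance to the core, supported in the $2$-neighborhood. That neighborhood has area $O(\ell_k)$, and $\log f_k$ is $1$-Lipschitz. We obtain points $y_k$ on the core with $f_k(y_k)\ge a'/\ell_k$, for some constant $a'>0$.

\smallskip\noindent\emph{Step 5: conclusion.}
Apply Step 2 at the points $y_k$. The widths of the collars tend to infinity, and $f_k/f_k(y_k)\le2/a'$ on them. So the limit function is bounded. Inside the lifted collar, $\nu_k$ is carried by the axis, with weight at most its total mass divided by $\ell_k$. This weight is $o(f_k(y_k))$. By Step 2 the limit function is unbounded, a contradiction.
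\end{proof}

\begin{proof}[Proof of Theorem \ref{t:gromov}]
Let $c_0=\inf_\Teich C_-$ and $K_0=-1/(2\log\cos\frac\theta4)$. We show that $c_0\le K_0\delta$, so that $K=2K_0$ works. We may assume $c_0>0$. Put $\varepsilon=\theta/|\chi(S)|$ and
\[\Psi=\log C_-+\varepsilon\log W.\]
This function is continuous and bounded below. Fix $j_0\in\Teich$, and let $d_\Teich$ be the Teichm\"uller distance. It is proper, so $\Psi+\frac1kd_\Teich(j_0,\cdot)$ attains its minimum at some $j_k$. Since $\Psi(j_k)\le\Psi(j_0)$, the numbers $W(j_k)$ are bounded.

Near $j_k$, the function $W$ is the maximum of $1$ and finitely many functions $-\log L_j(\alpha)$. Let $\mathcal N_k$ be the convex hull of the measures $\varepsilon\, m_\alpha/W(j_k)$ for the curves $\alpha$ that realize this maximum at $j_k$, together with $0$ if $W(j_k)=1$. By Lemma \ref{l:variation}, the right derivative of $\varepsilon\log W$ in the direction $h$ is $-\min_{\mathcal N_k}I(\nu)(h)$. Lemma \ref{l:danskin} and the minimality of $j_k$ then give
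\[\min_{m\in\cM_-,\ \nu\in\mathcal N_k}I(m+\nu)(h)\le\|h\|/k\qquad\text{for all }h\in T_{j_k}\Teich,\]
where $\|\cdot\|$ is the Teichm\"uller norm. By the Hahn--Banach theorem, there are $m_k\in\cM_-$ and $\nu_k\in\mathcal N_k$ such that $I(m_k+\nu_k)$ has dual norm at most $1/k$.

By Mumford's compactness theorem, after extracting a subsequence and changing the markings, the hyperbolic metrics converge smoothly. We may also assume that $m_k\to m$ and $\nu_k\to\nu$. The limit satisfies the hypotheses of Lemma \ref{l:angle}, so two geodesics in the support of $m$ cross at an angle at least $\theta$. For large $k$, two geodesics in the support of $m_k$ then cross at an angle greater than $\theta/2$. By Lemma \ref{l:tight} we may take them tight. Lemma \ref{l:crossing}(b) gives
\[e^\delta\big(\cos\tfrac\theta4\big)^{2C_-(j_k)}\ge1.\]
Hence $c_0\le C_-(j_k)\le K_0\delta$.
\end{proof}

\section{Higher rank representations and perspectives}\label{s:higher}

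Corollary \ref{c:maximal} follows from Theorem \ref{t:main}, applied to the trivial action $\rho$, and from the next proposition.

\begin{prop}
If $\sigma:\Gamma\to\Sp(2n,\R)$ is maximal, then $E(x,y)=\frac2n\log\|\Lambda^n\sigma(x^{-1}y)\|$ is a reverse Ptolemaic metric, and $L_E=L_\sigma$.
\end{prop}

\begin{proof}
We use the Euclidean operator norm. The singular values of a symplectic matrix are stable under inversion, so $E$ is a left-invariant pseudo-metric. Gelfand's formula gives $L_E=L_\sigma$.

By \cite{BILW}, $\sigma$ is Anosov, with a continuous equivariant map $\phi$ from $\partial\Gamma$ to the space of Lagrangians. This map sends distinct points to transverse Lagrangians, and positively ordered triples to maximal triples. By \cite[Theorems 1.3 and 5.3]{GGKW}, the $n$-th singular value of $\sigma(x)$ grows exponentially with the word length. Moreover, the span of the first $n$ left singular vectors of $\sigma(x)$ tends to $\phi(\xi)$ as $x\to\xi$. In particular, $E$ is quasi-isometric to a word metric.

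For $\xi\ne\eta$, let $\Omega(\xi,\eta)>0$ be the absolute value of the determinant formed by orthonormal bases of $\phi(\xi)$ and $\phi(\eta)$. As $x\to\xi$ and $y\to\eta$, the normalized operators $\Lambda^n\sigma(x)^{-1}$ and $\Lambda^n\sigma(y)$ accumulate only on operators of rank one. The Cartan decomposition gives
\[\frac{\|\Lambda^n\sigma(x^{-1}y)\|}{\|\Lambda^n\sigma(x^{-1})\|\,\|\Lambda^n\sigma(y)\|}\longrightarrow\Omega(\xi,\eta).\]
The ends of long word geodesics through $1$ accumulate on pairs of distinct boundary points. By compactness, $E$ is therefore geometric.

It also follows that the two terms of \eqref{eq:reverse} converge to
\[\Big(\frac{\Omega_{12}\Omega_{34}}{\Omega_{13}\Omega_{24}}\Big)^{1/n}\quad\text{and}\quad\Big(\frac{\Omega_{14}\Omega_{23}}{\Omega_{13}\Omega_{24}}\Big)^{1/n}.\]
These ratios can be computed with arbitrary bases. In the affine chart of Lagrangians transverse to $\phi(\xi_4)$, the points $\phi(\xi_1),\phi(\xi_2),\phi(\xi_3)$ are symmetric matrices $X_1,X_2,X_3$. By maximality, $A=X_2-X_1$ and $B=X_3-X_2$ are definite of the same sign, say positive. The sum of the two limits is
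\[\frac{(\det A)^{1/n}+(\det B)^{1/n}}{\det(A+B)^{1/n}},\]
which is at most $1$ by Minkowski's determinant inequality.
\end{proof}

Theorem \ref{t:main} also compares rank one with higher rank. If a maximal representation is longer than a $\CAT(-1)$ action on simple curves, then it is longer on all curves, and a Fuchsian representation separates them.

Two questions remain. Our proof of Theorem \ref{t:gromov} uses compactness and gives no value for $K$. The hyperbolic plane shows that $K\ge1/\log2$, and we do not know the optimal constant. Second, Deroin and Tholozan \cite{DT} ask whether the Hitchin section maximizes lengths in each fiber of the Hitchin fibration. The present method says nothing about this. It would first require an analogue of Theorem \ref{t:main} in which Hitchin representations play the role of Fuchsian ones.

\end{document}
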